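\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Lebesgue Spectrum for Product Translation Flows]
{Lebesgue Spectrum for Time-Changes\\ of Product Translation Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Translation flows, time-changes, Lebesgue spectrum, twisted cocycle, decoupling.}
\subjclass[2020]{37A30, 37A25, 37E35, 37C10}

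\begin{document}

\begin{abstract}
We prove that a typical smooth time-change of the product of a higher genus translation flow with a circle flow has Lebesgue spectrum of countable multiplicity, and in particular is mixing. This holds for every non-zero speed on the circle and almost every translation surface, and it carries over to all ergodic extensions of the product flow. The proof rests on a decoupling inequality for the curve traced by the twisted ergodic integrals.
\end{abstract}

\maketitle

\section{Introduction}

\noindent The link between cohomological equations and time-changes goes back to Kolmogorov \cite{Ko}: every smooth time-change of a Diophantine linear flow on a torus is smoothly conjugate to a linear flow. For translation flows in higher genus, G.~Forni \cite{F97} found distributional obstructions to solving the equation. In \cite{F22b} he solved the twisted equation and deduced that the product of a typical translation flow with a circle flow is stable in the sense of A.~Katok, with a space of obstructions of countable dimension. Few smooth time-changes of such a product are therefore smoothly trivial. The cohomological equation does not say how the remaining ones behave.

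For other parabolic flows this question has been studied by shearing arguments. Smooth time-changes of horocycle flows are mixing \cite{Ma} and have countable Lebesgue spectrum \cite{FU}, \cite{Ti}, \cite{FFK}. Non-trivial time-changes of nilflows in a dense class are mixing \cite{AFU}, \cite{AFRU}. Certain Liouville linear flows have analytic time-changes which are mixing on $\T^3$ \cite{Fa} and have countable Lebesgue spectrum on $\T^5$ \cite{AFK}. To our knowledge, not even mixing was known for smooth time-changes of the flows of \cite{F22b}.

\medskip
\noindent In this paper we determine the spectral type of their typical time-changes. Let $M$ be a translation surface of unit area with singular set $\Sigma$, and let $\varphi_t$ be its vertical flow, with generator $S$. Let $\T=\R/\Z$. For $c\neq0$ the vector field $X_c=S+c\,\partial/\partial\theta$ generates the product flow
$$
\Phi_t(x,\theta)=(\varphi_tx,\theta+ct)\qquad\text{on } Y:=M\times\T .
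$$
For a positive function $\alpha$, the flow of $X_c/\alpha$ preserves the measure $\alpha\,d\mathrm{vol}$. A flow has \emph{countable Lebesgue spectrum} if its Koopman group on functions of zero average is unitarily equivalent to a countably infinite sum of copies of the regular representation of $\R$. ``Almost every surface'' refers to the Masur--Veech measure of any stratum.

\begin{theorem}\label{thm:main}
Let $c\neq0$. For almost every translation surface $M$ of genus $g\geq2$ there is a centered Gaussian probability measure $\PP$ on $C^\infty(Y)$, carried by functions supported in a fixed compact subset of $(M\setminus\Sigma)\times\T$, with the following property. For every $\alpha_0\in C^\infty(Y)$ and for $\PP$-almost every $\beta$, if $\alpha=\alpha_0+\beta$ is positive, then the flow of $X_c/\alpha$ has countable Lebesgue spectrum.
\end{theorem}

\begin{remark}
The genus and the circle factor are both needed. In genus one, Kolmogorov's argument shows that all smooth time-changes of almost every product flow have pure point spectrum. Without the circle, no smooth time-change of a translation flow is mixing, by a theorem of Katok \cite{Ka}.
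\end{remark}

\noindent Shearing does not seem sufficient for Theorem~\ref{thm:main}. The circle is the only transverse direction along which nearby orbits are never split by the cone points. The shear in that direction is given by twisted ergodic integrals, which are at most of order $t^{1/2+\varepsilon}$ for almost every frequency, and it vanishes somewhere on each circle. Stationary phase along the circles thus suggests a decay of correlations no faster than $t^{-1/4}$, which is not square integrable.

Our argument uses no regularity of $\alpha_0$ or of the observables, so it applies to extensions. Let $\Psi_t$ be a measure-preserving flow on a standard probability space $(\Omega,\nu)$, and let $\alpha$ be a bounded function with $\inf\alpha>0$. The time-change $\Psi^\alpha$ preserves $\alpha\nu$ and is defined by
\begin{equation}\label{eq:A}
\Psi^\alpha_{A_t(z)}z=\Psi_tz,\qquad A_t(z):=\int_0^t\alpha(\Psi_sz)\,ds .
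\end{equation}

\begin{theorem}\label{thm:ext}
The surfaces $M$ and the measures $\PP$ in Theorem~\ref{thm:main} can be chosen so that the following holds. Let $(\Omega,\nu,\Psi)$ be any ergodic flow with a factor map $p$ onto $(Y,\mathrm{vol},\Phi)$, and let $\alpha_0$ be any bounded measurable real function on $\Omega$. For $\PP$-almost every $\beta$, if $\alpha=\alpha_0+\beta\circ p$ has positive infimum, then $\Psi^\alpha$ has countable Lebesgue spectrum.
\end{theorem}

\begin{corollary}\label{cor:main}
Let $k\geq1$ and let $c_1,\dots,c_k$ be rationally independent. For almost every translation surface $M$ of genus $g\geq2$, consider the product of its vertical flow with the linear flow of speed $(c_1,\dots,c_k)$ on $\T^k$. The positive functions $\alpha\in C^\infty(M\times\T^k)$ which define a time-change with countable Lebesgue spectrum, hence a mixing one, are dense and prevalent \cite{HSY} among all positive smooth functions.
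\end{corollary}

\noindent These results stop short of a dichotomy: we do not prove that \emph{every} non-trivial time-change is mixing. Also, the theorems of \cite{F22b} hold in almost every direction on \emph{every} surface, whereas ours hold for almost every surface.

\medskip
\noindent The proof runs as follows. Averaging over $\beta$ reduces absolute continuity to counting the approximate solutions of $\Xi(s_1)-\Xi(s_2)=\Xi(s_3)-\Xi(s_4)$, where the curve $\Xi$ records twisted ergodic integrals at all the frequencies $nc$. We show that at every large scale this equation has only the trivial solutions, up to a small power of the scale. The dynamical input is the positivity of the top exponent of the twisted cocycle of Bufetov--Solomyak \cite{BS} and Forni \cite{F22a}, proved by H.~Rajabzadeh and P.~Safaee \cite{RS23}. The local statement is then iterated over the scales, and an average over the circle gives a power saving.

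Several of the tools are borrowed. The Gaussian average is the one used by Kahane for images of measures under Gaussian processes \cite{Kah}. The fourth moment estimate follows the biorthogonality argument of C\'ordoba and Fefferman \cite{Co}, iterated as in decoupling theory \cite{BD}. The use of thin flow boxes to bound the multiplicity comes from \cite{FFK}.

\medskip
\noindent Section~\ref{sec:cocycle} collects what we need about the twisted cocycle and realizes it by smooth functions. Section~\ref{sec:separation} proves the separation property of twisted ergodic integrals, and section~\ref{sec:decoupling} the decoupling inequality. In section~\ref{sec:spectrum} we establish absolute continuity (\S\ref{ss:ac}) and infinite multiplicity (\S\ref{ss:mult}), and then derive the main results (\S\ref{ss:proofs}). Throughout, $e(t):=\exp(2\pi\imath t)$.

\section{The twisted cocycle on translation surfaces}\label{sec:cocycle}

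\noindent We use Veech's zippered rectangles \cite{Ve}, \cite{Yo}. Almost every surface contains a horizontal segment $I$ on which the return map of $\varphi$ is an interval exchange, with an irreducible permutation $\pi$ of an alphabet $\cA$ of $d$ letters and a length vector $\lambda\in\R_+^\cA$. The return time equals a constant $h_a$ on the subinterval $I_a$. The vector $h$ belongs to a rational subspace $H(\pi)\subset\R^\cA$ of dimension $2g$. A property which holds for Lebesgue almost all $(\lambda,h)$ and is unaffected by rescaling $\lambda$ holds for almost every surface. We fix $\pi$ with $g\geq2$ and put
$$
\T_\pi:=H(\pi)/(H(\pi)\cap\Z^\cA)\cong\T^{2g}.
$$

Fix a base point inside $I$. Let $\gamma_a$ be the loop which moves along $I$ to $I_a$, follows the flow until it returns to $I$, and moves back along $I$. These loops freely generate $\pi_1(M\setminus\Sigma)$, and $\int_{\gamma_a}dy=h_a$, where $y$ is the vertical coordinate. The space $H(\pi)$ consists of the periods over the $\gamma_a$ of the classes in $H^1(M,\R)$. So each $\zeta\in\T_\pi$ defines a character $\xi(\gamma_a)=e(\zeta_a)$ which is trivial on the loops around the points of $\Sigma$.

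For a word $w=a_1\cdots a_m$ define the row vector
$$
P(w,\zeta):=\sum_{j=1}^m e(\zeta_{a_1}+\dots+\zeta_{a_{j-1}})\,\mathbf e_{a_j}\in\C^\cA .
$$
A column vector $v\in\C^\cA$ determines a function $b_v$ on $\pi_1(M\setminus\Sigma)$ by
$$
b_v(\gamma_a)=v_a,\qquad b_v(\gamma\gamma')=b_v(\gamma)+\xi(\gamma)b_v(\gamma').
$$
Then $b_v(\gamma_{a_1}\cdots\gamma_{a_m})=P(w,\zeta)v$. Let $V(\zeta)$ be the space of those $v$ for which $b_v$ vanishes on the loops around the points of $\Sigma$. For such $v$, the function $b_v$ descends to $\pi_1(M)$.

\medskip
\noindent A word is \emph{admissible} if it is the itinerary of an orbit segment of the interval exchange. Let $W^k_a$, $a\in\cA$, be the itineraries of the $d$ towers after $k$ steps of Zorich induction. We call them the words of level $k$. Every orbit is a concatenation of words of level $k$, and the decompositions at different levels are nested. There is $\vartheta>0$ such that, for almost every $\lambda$:
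\begin{enumerate}
\item[(Z1)] $k^{-1}\log|W^k_a|\to\vartheta$ for every $a\in\cA$;
\item[(Z2)] for every $\varepsilon>0$ and all large $k$, each word of level $k$ occurs in each word of level $\lceil(1+\varepsilon)k\rceil$.
\end{enumerate}
Both follow from the ergodicity of the Zorich map and the integrability of its cocycle \cite{Zo}. Indeed, a fixed induction path with a positive matrix recurs with positive frequency, so the gaps between its occurrences are $o(k)$. This gives (Z2). The Furstenberg--Kesten theorem gives (Z1) for the longest word, and (Z2) extends it to the others.

The twisted cocycle $B_k(\lambda,\zeta)$ is the matrix with rows $P(W^k_a,\zeta)$. It is a cocycle over the extension of the Zorich map by the tori $\T_\pi$. It is log-integrable together with its inverse, because its determinant has modulus one and its entries are bounded by those of the Zorich cocycle.

\begin{theorem}[{\cite[Main Theorem and \S3]{RS23}}]\label{thm:RS}
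Let $g\geq2$. The toral extension of the Zorich map is ergodic for the Zorich measure times the Haar measure on the fibers $\T_\pi$, and the top exponent $\vartheta'$ of the twisted cocycle is positive. Thus $k^{-1}\log\|B_k(\lambda,\zeta)\|\to\vartheta'>0$ for almost all $(\lambda,\zeta)$.
\end{theorem}

\noindent We put $\chi:=\vartheta'/\vartheta\in(0,1]$.

\begin{lemma}\label{lem:growth}
For almost every $\lambda$ there is a trigonometric polynomial $q:\T_\pi\to\C^\cA$, with $q(\zeta)\in V(\zeta)$ and $|q(\zeta)|\leq1$ for all $\zeta$, which has the following property. For every $\varepsilon>0$ there are a set $G\subset\T_\pi$ of positive measure and a constant $C$ such that, for all $\zeta\in G$:
\begin{enumerate}
\item[(a)] $|P(w,\zeta)|\leq C|w|^{\chi+\varepsilon}$ for every admissible word $w$;
\item[(b)] every admissible word of length $m\geq C$ has a subword $W$ such that $|P(W,\zeta)q(\zeta)|\geq m^{\chi-\varepsilon}$.
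\end{enumerate}
\end{lemma}

\begin{proof}
We first show that the top exponent is attained in $V$; compare the invariant subbundles of \cite{RS25}. Represent the loops around the points of $\Sigma$ by words $\delta_i$ in the $\gamma_a^{\pm1}$ which depend only on $\pi$. Put $R(\pi,\zeta)v=(b_v(\delta_i))_i$, so that $V(\zeta)=\ker R(\pi,\zeta)$.

After $k$ steps of induction we have the same surface, with new generators given by the words $W^k_a$, and $b_v$ takes the values $B_kv$ on them. Since $\xi(\delta_i)=1$, we have $b_v(\gamma\delta_i\gamma^{-1})=\xi(\gamma)b_v(\delta_i)$. Hence the induced data $(\pi^k,\zeta^k)$ satisfy
$$
|R(\pi^k,\zeta^k)B_kv|=|R(\pi,\zeta)v| .
$$
So $V$ is an invariant subbundle, and the cocycle on $\C^\cA/V$ preserves a measurable norm. By Poincar\'e recurrence the top exponent of this quotient is not positive. The top exponent of a block triangular cocycle is the larger of those of its diagonal blocks \cite[Lemma 3.6]{FK}. Therefore the top exponent on $V$ is $\vartheta'$.

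The entries of $R(\pi,\cdot)$ are trigonometric polynomials. Take a basis of its kernel over their field of fractions and clear denominators. This gives finitely many trigonometric polynomials, which we normalize to be bounded by $1$, that lie in $V(\zeta)$ for all $\zeta$ and span it for almost all $\zeta$. For almost every $\lambda$ one of them, which we call $q$, satisfies
$$
k^{-1}\log|B_k(\lambda,\zeta)q(\zeta)|\to\vartheta'
$$
on a set of $\zeta$ of positive measure. By Egorov's theorem, this limit and that of Theorem~\ref{thm:RS} are uniform on a set $G$ of positive measure.

By (Z1), a word of level $k+1$ consists of $e^{o(k)}$ words of level $k$. Hence an admissible word $w$ is a concatenation of words of level $k\leq(1+o(1))\vartheta^{-1}\log|w|$, with $e^{o(k)}$ words of each level $k$. This gives (a).

For (b), take $\varepsilon'>0$ small and $k=\lfloor(1+\varepsilon')^{-2}\vartheta^{-1}\log m\rfloor$. By (Z1), an admissible word of large length $m$ contains a word of level $\lceil(1+\varepsilon')k\rceil$. By (Z2) it contains every $W^k_a$. Choose $a$ which maximizes $|P(W^k_a,\zeta)q(\zeta)|$.
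\end{proof}

\noindent A point of $M$ is \emph{regular} if its orbit never meets $\Sigma$.

\begin{lemma}\label{lem:smooth}
There are a compact set $K\subset M\setminus\Sigma$ and constants $C,C_k$, depending only on $M$ and $I$, such that the following holds. For all $\sigma\in\R$ and all $v\in V(\sigma h)$ with $|v|\leq1$, there is a smooth function $f$ supported in $K$, with $\|f\|_{C^k}\leq C_k(1+|\sigma|)^k$ for all $k$, such that
$$
\Big|\int_0^te(\sigma s)f(\varphi_sx)\,ds-P(a_1\cdots a_j,\sigma h)v\Big|\leq C
$$
for all $t\geq0$ and all regular $x\in I$. Here $a_1a_2\cdots$ is the itinerary of $x$, and $j$ is the number of its returns to $I$ in the time interval $(0,t]$.
\end{lemma}

\begin{proof}
Let $\tilde M$ be the universal cover of $M$, with deck group $\Pi=\pi_1(M)$. Let $\tilde I$ be the lift of $I$ through the base point, and let $y$ be the primitive of $dy$ which vanishes on $\tilde I$. By lifting a suitable partition of unity on $M$ we obtain $\psi\in C_c^\infty(\tilde M)$, locally constant near the preimage of $\Sigma$, with $\sum_{\gamma\in\Pi}\psi\circ\gamma^{-1}=1$. Put
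$$
u:=\sum_{\gamma\in\Pi}b_v(\gamma)\,\psi\circ\gamma^{-1},\qquad f:=e(-\sigma y)\,Su .
$$
Then $u\circ\gamma=b_v(\gamma)+\xi(\gamma)u$ and $e(\sigma y)\circ\gamma=\xi(\gamma)e(\sigma y)$. So $f$ descends to $M$, and it vanishes on a fixed neighborhood of $\Sigma$. On a compact subset of $\tilde M$ only finitely many $\gamma$ contribute to $u$, and their coefficients are bounded uniformly in $\sigma$ and $v$. This gives the bounds on $f$.

The integral in the statement is the increment of $u$ along the lifted orbit. That orbit starts on $\tilde I$ and ends at $\gamma z$, where $\gamma=\gamma_{a_1}\cdots\gamma_{a_j}$ and $z$ lies in a fixed compact set. The increment is therefore $b_v(\gamma)+O(1)$.
\end{proof}

\section{Separation of twisted ergodic integrals}\label{sec:separation}

\begin{definition}
A quadruple $(s_1,s_2,s_3,s_4)$ of real numbers is \emph{$\Delta$-separated} if
$$
\max(|s_1-s_2|,|s_3-s_4|)>\Delta\quad\text{and}\quad\max(|s_1-s_3|,|s_2-s_4|)>\Delta .
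$$
\end{definition}

\noindent For such a quadruple, the step function
\begin{equation}\label{eq:step}
1_{(-\infty,s_1]}-1_{(-\infty,s_2]}-1_{(-\infty,s_3]}+1_{(-\infty,s_4]}
\end{equation}
is constant and non-zero on an interval of length at least $\Delta/3$. To see this, arrange the four points in increasing order. The function is non-zero on the first and on the last gap. If both are shorter than $\Delta/3$, separation forces the first two points to carry the same sign. The function is then non-zero on the middle gap as well, and that gap is longer than $\Delta/3$.

\medskip
\noindent Fix $\lambda$ which satisfies (Z1), (Z2) and Lemma~\ref{lem:growth}, and a rational number $\rho\in(0,\chi/100)$. Put $\varepsilon=\chi\rho/100$. For a large power of two $\ell$, put
$$
\Delta=\ell^{1-\rho},\qquad r=\ell^{1-2\rho},\qquad H=\ell^{\chi(1-3\rho/2)} .
$$
Then, for large $\ell$,
\begin{equation}\label{eq:scales}
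(r\log\ell)^{\chi+\varepsilon}\leq H\ell^{-\chi\rho/4},\qquad
\Big(\frac{\Delta}{4\log\ell}\Big)^{\chi-\varepsilon}\geq H\ell^{\chi\rho/4}.
\end{equation}

Take the first level at which all the words $W^k_a$ are longer than $\ell\log\ell$, and let $\mathcal U$ be the set of admissible words $W^k_aW^k_b$ at that level. By (Z1) they have length at most $\ell^{1+\varepsilon}$. Every admissible word of length at most $\ell\log\ell$ occurs in one of them.

A \emph{test} consists of a word $U=a_1\cdots a_m\in\mathcal U$ and a $(\Delta/\log\ell)$-separated quadruple $(j_1,\dots,j_4)$ of multiples of $\lfloor r\rfloor$ in $[0,m]$. There are at most $\ell^{9\rho}$ tests. For a test, put $Z_j(\zeta)=P(a_1\cdots a_j,\zeta)q(\zeta)$ and
$$
D(\zeta):=Z_{j_1}(\zeta)-Z_{j_2}(\zeta)-Z_{j_3}(\zeta)+Z_{j_4}(\zeta).
$$
The errors made in rounding to multiples of $\lfloor r\rfloor$ will be controlled by
$$
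N(\zeta):=\max\{|P(w,\zeta)|:\ w\text{ admissible},\ |w|\leq r\log\ell\}.
$$

\begin{lemma}\label{lem:one}
For large $\ell$ and for every test, the set
$$
\mathcal E:=\{\zeta\in\T_\pi:\ |D(\zeta)|\geq2H,\ N(\zeta)\leq H/\log\ell\}
$$
has Haar measure at least $\ell^{-5\rho}$.
\end{lemma}

\begin{proof}
Fix an integer vector $\eta\in H(\pi)$ with positive entries. Let $\zeta$ belong to the set $G$ of Lemma~\ref{lem:growth}, and consider the points $\zeta+t\eta$ with $|t|\leq1/r$. Summation by parts in (a) gives
$$
|P(w,\zeta+t\eta)|\leq C(1+|t||w|)|w|^{\chi+\varepsilon}.
$$
By \eqref{eq:scales}, it follows that $N(\zeta+t\eta)\leq H/\log\ell$. Cutting $U$ into blocks of length $\lfloor r\rfloor$, we also get $|D(\zeta+t\eta)|\leq C\ell^{2\rho+\varepsilon}H$.

Let $\kappa_j$ be the value at $j$ of the step function \eqref{eq:step} of $(j_1,\dots,j_4)$. Put
$$
y_j=\eta_{a_1}+\dots+\eta_{a_{j-1}},\qquad u_j=\kappa_j\big(Z_j(\zeta)-Z_{j-1}(\zeta)\big),\qquad
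D_0(t)=\sum_{j=1}^mu_je(ty_j).
$$
The function $D_0(t)$ is $D(\zeta+t\eta)$ with $q$ frozen at $\zeta$. Hence, for $|t|\leq1/r$,
\begin{equation}\label{eq:frozen}
|D_0(t)-D(\zeta+t\eta)|\leq Cm/r\leq H,\qquad |D_0(t)|\leq\ell^{3\rho}H .
\end{equation}

Let $F(y)=\sum_{y_j<y}u_j$. By (a), for all $y,y'$,
$$
|F(y)-F(y')|\leq C(1+|y-y'|)^{\chi+\varepsilon}.
$$
Apply (b) to a subword of $U$ of length $\lceil\Delta/(4\log\ell)\rceil$ on which $\kappa_j$ is constant and non-zero. By \eqref{eq:scales} we find $y<y'\leq y+\Delta$ such that
$$
|F(y')-F(y)|\geq H\ell^{\chi\rho/4}.
$$
Let $\psi$ be a Schwartz function with integral $1$ whose Fourier transform is supported in $[-1,1]$, and let $\psi_r=r^{-1}\psi(\cdot/r)$. Then $|F*\psi_r-F|\leq Cr^{\chi+\varepsilon}\leq H$ everywhere. The derivative of $F*\psi_r$ is $\sum_ju_j\psi_r(\cdot-y_j)$, so Fourier inversion gives
$$
\tfrac12H\ell^{\chi\rho/4}\leq|F*\psi_r(y')-F*\psi_r(y)|
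\leq C\int_{-1/r}^{1/r}|D_0(t)|\min(\Delta,|t|^{-1})\,dt .
$$
The set where $|D_0|\leq3H$ contributes at most $CH\log\ell$ to the last integral. So its complement contributes at least $H$. By \eqref{eq:frozen} this complement has measure at least $\ell^{-3\rho}/\Delta=\ell^{-4\rho}/r$, and $\zeta+t\eta\in\mathcal E$ for every $t$ in it.

We now integrate over $\zeta\in G$. Since Haar measure is translation invariant, $|\mathcal E|\geq\frac12|G|\,\ell^{-4\rho}\geq\ell^{-5\rho}$.
\end{proof}

\noindent A single frequency detects a given test only with small probability. The multiples of $\zeta$ compensate for this. The variance bound in the next proof is of Tur\'an--Kubilius type.

\begin{lemma}\label{lem:primes}
For almost every $\zeta\in\T_\pi$, for all large $\ell$ and for every test, there are at least $\ell^{20\rho}$ primes $n\leq2\ell^{30\rho}$ such that
\begin{equation}\label{eq:detect}
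|D(n\zeta)|\geq H,\qquad N(n\zeta)\leq2H/\log\ell .
\end{equation}
\end{lemma}

\begin{proof}
Fix a test and identify $\T_\pi$ with $\T^{2g}$. The functions $D$ and $N$ have Lipschitz constants $O(\ell^{2+2\varepsilon})$. So the inequalities $|D|\geq H$ and $N\leq2H/\log\ell$ hold on the $\ell^{-3}$-neighborhood $\mathcal E'$ of $\mathcal E$. Let $u$ be the convolution of $1_{\mathcal E}$ with the product Fej\'er kernel of order $\ell^4$. Then $0\leq u\leq1$, the mean of $u$ is $\mu=|\mathcal E|\geq\ell^{-5\rho}$, and $u\leq C/\ell$ outside $\mathcal E'$.

Let $\mathcal P$ be the set of primes in $[\ell^{30\rho},2\ell^{30\rho}]$, so that $\#\mathcal P\geq\ell^{29\rho}$. The Fourier coefficient of $\sum_{n\in\mathcal P}u(n\zeta)$ at a vector $k\neq0$ is
$$
\sum_{n\in\mathcal P,\ n\mid k}\hat u(k/n).
$$
It vanishes unless $|k|_\infty\leq2\ell^{4+30\rho}$. A non-zero vector of this size is divisible by at most $C_\rho$ elements of $\mathcal P$, where $C_\rho$ depends only on $\rho$. By the Cauchy--Schwarz inequality and Parseval's identity, the variance of $\sum_{n\in\mathcal P}u(n\zeta)$ is at most
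$$
C_\rho\,\#\mathcal P\,\|u\|_2^2\leq C_\rho\,\mu\,\#\mathcal P .
$$
By Chebyshev's inequality, the sum is at least $\mu\,\#\mathcal P/2$ outside a set of measure $4C_\rho\ell^{-24\rho}$. Outside that set, at least $\mu\,\#\mathcal P/4\geq\ell^{20\rho}$ of the points $n\zeta$ lie in $\mathcal E'$.

The union of the exceptional sets over all tests has measure $O(\ell^{-15\rho})$. This is summable over the powers of two, and the Borel--Cantelli lemma concludes the proof.
\end{proof}

\noindent Lemma~\ref{lem:primes} involves only $\lambda$ and $\zeta$, and not $h$. Hence, for fixed $c\neq0$ and almost every surface, it holds at $\zeta=ch$ for all rational $\rho\in(0,\chi/100)$. We fix such a surface $M$ for the rest of the paper. By the theorem of Avila and Forni \cite{AF}, we may also assume that $\varphi$ is weakly mixing. In particular it has no closed orbits.

For $n\geq1$, let $f_n$ be the function given by Lemma~\ref{lem:smooth} for $\sigma=nc$ and $v=q(nch)$. For a regular point $x\in M$, put
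$$
\Gamma_n(s)=\Gamma^x_n(s):=\int_0^se(nc\tau)f_n(\varphi_\tau x)\,d\tau .
$$

\begin{proposition}\label{prop:sep}
Let $\rho\in(0,\chi/100)$ be rational. The following holds for all large real $\ell$, all regular $x$, and all $\ell^{1-\rho}$-separated quadruples $(s_1,\dots,s_4)\in[0,\ell]^4$. There are at least $\ell^{20\rho}$ integers $n\in[1,\ell^{31\rho}]$ for which
$$
z_n:=\Gamma_n(s_1)-\Gamma_n(s_2)-\Gamma_n(s_3)+\Gamma_n(s_4)
$$
satisfies $|z_n|\geq\ell^{\chi/2}$, and
$$
|\Gamma_n(s)-\Gamma_n(s')|\leq|z_n|/10\quad\text{for all } s,s'\in[0,\ell]\text{ with }|s-s'|\leq\ell^{1-2\rho}.
$$
\end{proposition}

\begin{proof}
We use the tests and the quantities $r,H,N$ attached to the power of two $\ell'\in[\ell,2\ell)$. Extend the orbit segment backward to its last visit to $I$. Its itinerary has length $O(\ell)$, so it occurs in some $U\in\mathcal U$.

Each time $s\in[0,\ell]$ now corresponds to a position $j(s)$ in $U$, and differences of times and of positions are comparable up to a bounded error. By Lemma~\ref{lem:smooth},
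$$
\Gamma_n(s)-\Gamma_n(s')=\upsilon_n\big(Z_{j(s)}(n\zeta)-Z_{j(s')}(n\zeta)\big)+O(1),
$$
where $|\upsilon_n|=1$ and $\upsilon_n$ does not depend on $s,s'$. Rounding the positions $j(s_i)$ down to multiples of $\lfloor r\rfloor$ produces a test. For the primes $n$ in \eqref{eq:detect} we get
$$
|z_n|\geq|D(n\zeta)|-4N(n\zeta)-O(1)\geq H/2\geq\ell^{\chi/2}.
$$
If $|s-s'|\leq\ell^{1-2\rho}$, then $|\Gamma_n(s)-\Gamma_n(s')|\leq N(n\zeta)+O(1)\leq H/20$.
\end{proof}

\section{A decoupling inequality}\label{sec:decoupling}

\noindent Let $(\omega_n)_{n\geq1}$ be independent complex random variables whose real and imaginary parts are independent standard Gaussians. For a summable sequence of positive weights $(\varpi_n)$, put
\begin{equation}\label{eq:beta}
\beta(x,\theta):=\re\sum_{n\geq1}\varpi_n\,\omega_n\,f_n(x)\,e(n\theta).
\end{equation}
For a regular point $x$, consider the curve of sequences
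$$
\Xi(s):=(\varpi_n\Gamma^x_n(s))_{n\geq1}.
$$
For a sequence $z=(z_n)$, write $|z|$ for its Hilbert norm, $\omega(z)=\re\sum_n\omega_nz_n$, and $R_\theta z=(e(n\theta)z_n)$. Then
\begin{equation}\label{eq:integral}
\int_s^u\beta(\Phi_\tau(x,\theta))\,d\tau=\omega\big(R_\theta(\Xi(u)-\Xi(s))\big).
\end{equation}
For a real parameter $E$, the Gaussian kernel
$$
\mathcal K(z):=\E\,e^{\imath E\omega(z)}=e^{-E^2|z|^2/2}
$$
is positive and invariant under $R_\theta$.

Fix an integer $k\geq1$ and a rational number $\rho=\rho_k\in(0,\chi/(200k))$. In the next two propositions we assume that $T\geq2$ and
\begin{equation}\label{eq:hyp}
|E|\geq1/k,\qquad \varpi_n\geq n^{-k}\quad\text{for all }n\leq T .
\end{equation}
The constants depend on $M$, $c$ and $k$, but not otherwise on $T$, $E$ or the weights. If $\ell\leq3T$, then the integers $n$ given by Proposition~\ref{prop:sep} are at most $T$, and
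\begin{equation}\label{eq:large}
\varpi_n|z_n|\geq\ell^{\chi/2-31k\rho}\geq\ell^{\chi/4}.
\end{equation}

For an interval $J$, put $\Theta_J=\int_Je^{\imath E\omega(\Xi(s))}\,ds$. Then
\begin{equation}\label{eq:energy}
\E|\Theta_J|^4=\int_{J^4}\mathcal K\big(\Xi(s_1)-\Xi(s_2)-\Xi(s_3)+\Xi(s_4)\big)\,ds_1\cdots ds_4 .
\end{equation}
Let $\Lambda(\ell)$ be the supremum of this quantity over all regular $x$ and all intervals of length at most $\ell$. The integrand is positive, and moving $x$ along its orbit changes $\Xi$ only by a shift of the parameter, a translation and a rotation $R_\theta$. So it suffices to take $J=[0,\ell]$ in the supremum.

\begin{proposition}\label{prop:dec}
Under \eqref{eq:hyp}, we have $\Lambda(\ell)\leq C\ell^{2+\rho}$ for $1\leq\ell\leq3T$.
\end{proposition}

\begin{proof}
Let $\ell$ be large, and cut $[0,\ell]$ into $L=\lceil\ell^\rho\rceil$ equal intervals $J_1,\dots,J_L$. By \eqref{eq:large}, the $\ell^{1-\rho}$-separated quadruples contribute to \eqref{eq:energy} at most
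$$
\ell^4\exp(-\ell^{\chi/2}/2k^2)\leq1 .
$$
Every other quadruple lies in a box $J_{i_1}\times\dots\times J_{i_4}$ such that either $|i_1-i_2|,|i_3-i_4|\leq3$ or $|i_1-i_3|,|i_2-i_4|\leq3$. There are $O(L^2)$ such boxes. By H\"older's inequality, the integral over each of them is
$$
\E\big[\Theta_{J_{i_1}}\overline{\Theta_{J_{i_2}}}\,\overline{\Theta_{J_{i_3}}}\Theta_{J_{i_4}}\big]\leq\Lambda(\ell^{1-\rho}).
$$
Hence, with an absolute constant $C_0$,
$$
\Lambda(\ell)\leq C_0\,\ell^{2\rho}\Lambda(\ell^{1-\rho})+1 .
$$
If the claimed bound holds at $\ell^{1-\rho}$ with a constant $C\geq1$, the right hand side is at most $C_0C\ell^{2+\rho-\rho^2}+1$. This is at most $C\ell^{2+\rho}$ once $\ell$ exceeds a threshold $\ell_1$ independent of $C$. For $\ell\leq\ell_1$ the bound holds with $C=\ell_1^2$, since $\Lambda(\ell)\leq\ell^4$. The claim follows by induction on the scale.
\end{proof}

\noindent The trivial quadruples alone contribute about $\ell^2$ to \eqref{eq:energy}, so the exponent $2$ cannot be lowered. The power saving that we need comes from the circle. Put
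$$
\mathcal I_T(E):=\int_T^{2T}\!\!\int_Y\exp\Big(-\imath E\int_0^t\beta(\Phi_\tau z)\,d\tau\Big)\,dz\,dt .
$$

\begin{proposition}\label{prop:saving}
Under \eqref{eq:hyp}, we have $\|\mathcal I_T(E)\|_{L^2(\PP)}\leq C_kT^{-7\rho}$.
\end{proposition}

\begin{proof}
We may assume that $T$ is large. Put $\ell=3T$ and $r=\ell^{1-2\rho}$. For a set $Q\subset[0,\ell]^2$ and a regular point $x$, put
$$
\mathcal J^x(Q):=\int_Q\int_\T e^{-\imath E\omega(R_\theta(\Xi(u)-\Xi(s)))}\,d\theta\,ds\,du .
$$
Let $Q_0=\{(s,u):0\leq s\leq T,\ T\leq u-s\leq2T\}$. By \eqref{eq:integral} and the invariance of the volume,
$$
\mathcal I_T(E)=\frac1T\int_M\mathcal J^x(Q_0)\,dx .
$$
Moreover $\E|\mathcal J^x(Q)|^2=\int_\T m_Q(\delta)\,d\delta$, where
$$
m_Q(\delta):=\int_{Q\times Q}\mathcal K\big(\Xi(u)-\Xi(s)-R_\delta(\Xi(u')-\Xi(s'))\big)\,ds\,du\,ds'\,du' .
$$
In particular the norm of $\mathcal J^x(Q)$ in $L^2(\PP)$ increases with $Q$.

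Cut $[0,\ell]^2$ into $O(\ell^{4\rho})$ equal squares of side at most $r$. Let $Q=J\times J'$ be one of them which contains a point $(s_0,u_0)\in Q_0$. The number $m_Q(\delta)$ is the expectation of a product of four factors, each of which has the law of $\Theta_J$, of $\Theta_{J'}$, or of one of their conjugates. By H\"older's inequality and Proposition~\ref{prop:dec},
\begin{equation}\label{eq:alldelta}
m_Q(\delta)\leq\Lambda(r)\leq Cr^{2+\rho}\quad\text{for all }\delta .
\end{equation}

The quadruple $(u_0,s_0,s_0,s_0)$ is $\ell^{1-\rho}$-separated. Let $\mathcal N$ be the set of integers given for it by Proposition~\ref{prop:sep}. For $n\in\mathcal N$ and $(s,u)\in Q$,
$$
|\Gamma_n(u)-\Gamma_n(s)-z_n|\leq|z_n|/5 .
$$
Suppose that $|1-e(n\delta)|\geq1$ for some $n\in\mathcal N$. Then, on all of $Q\times Q$, the $n$-th coordinate of the argument of $\mathcal K$ has modulus at least $\varpi_n|z_n|/2$. By \eqref{eq:large} we get $m_Q(\delta)\leq1$.

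For every other $\delta$ we have $\re\sum_{n\in\mathcal N}e(n\delta)>\#\mathcal N/2$. By Parseval's identity these $\delta$ form a set of measure at most $4/\#\mathcal N\leq4\ell^{-20\rho}$. Together with \eqref{eq:alldelta}, this gives
$$
\E|\mathcal J^x(Q)|^2\leq C\ell^{-20\rho}r^{2+\rho}+1\leq C\ell^{2-23\rho}.
$$
We sum over the squares which meet $Q_0$ and integrate over $x$. By Minkowski's inequality,
$$
\|\mathcal I_T(E)\|_{L^2(\PP)}\leq CT^{-1}\ell^{4\rho}\ell^{1-23\rho/2}\leq C_kT^{-7\rho}.\qedhere
$$
\end{proof}

\noindent We can now choose the weights. From here on $T$ runs over the powers of two. Choose powers of two $2\leq T_1<T_2<\cdots$ such that
$$
C_k\sum_{T\geq T_k}T^{-7\rho_k}\leq2^{-k}.
$$
Put $\varpi_n=n^{-k}$ for $T_k\leq n<T_{k+1}$, and $\varpi_n=n^{-1}$ for $n<T_1$.

These weights decay faster than any power of $n$, while each $C^j$ norm of $f_n$ grows polynomially. So the series \eqref{eq:beta} converges almost surely in $C^\infty(Y)$, and its sum is supported in $K\times\T$. We let $\PP$ be its law.

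If $T_k\leq T<T_{k+1}$, then $\varpi_n\geq n^{-k}$ for all $n\leq T$. Proposition~\ref{prop:saving} therefore yields, for every $E_0>0$,
\begin{equation}\label{eq:summable}
\sum_T\ \sup_{|E|\geq E_0}\|\mathcal I_T(E)\|_{L^2(\PP)}<\infty .
\end{equation}

\section{Spectrum of the time-changes}\label{sec:spectrum}

\noindent Let $(\Omega,\nu,\Psi)$, $p$ and $\alpha_0$ be as in Theorem~\ref{thm:ext}, and let $\alpha=\alpha_0+\beta\circ p$. The function $A_t$ in \eqref{eq:A} makes sense whether or not $\alpha$ is positive. For bounded measurable functions $F,G$ on $\Omega$ and a bounded interval $J$, put
$$
\mathcal D^{F,G}_J(E):=\int_J\int_\Omega e^{-\imath EA_t(z)}F(\Psi_tz)\overline{G(z)}\,d\nu(z)\,dt .
$$

\subsection{Absolute continuity}\label{ss:ac}

\begin{lemma}\label{lem:tail}
Let $\mathcal C\subset\R\setminus\{0\}$ be compact. As $R\to\infty$ along the powers of two, $\mathcal D^{F,G}_{[-R,R]}$ converges to a limit $\mathcal D^{F,G}$, both in $L^2(\PP\times\mathcal C)$ and almost surely in $L^2(\mathcal C)$. Moreover
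$$
\big\|\mathcal D^{F,G}-\mathcal D^{F,G}_{[-R,R]}\big\|_{L^2(\PP\times\mathcal C)}\leq\epsilon(R)\|F\|_\infty\|G\|_\infty ,
$$
where $\epsilon(R)\to0$ and $\epsilon(R)$ does not depend on $F,G$.
\end{lemma}

\begin{proof}
Expand $\E|\mathcal D^{F,G}_{[T,2T]}(E)|^2$ as an integral over pairs $(t,z),(t',z')$. The expectation of the factor containing $\beta$ is positive, since it is the characteristic function of a centered Gaussian variable. It depends only on $t,t',p(z),p(z')$. The remaining factors do not depend on $\beta$, and their product has modulus at most $\|F\|_\infty^2\|G\|_\infty^2$. Hence
$$
\E|\mathcal D^{F,G}_{[T,2T]}(E)|^2\leq\|F\|_\infty^2\|G\|_\infty^2\,\E|\mathcal I_T(E)|^2 .
$$
The same bound holds on $[-2T,-T]$, because $\mathcal D^{F,G}_{-J}=\overline{\mathcal D^{G,F}_J}$. By \eqref{eq:summable} the norms of the dyadic pieces are summable, which gives all the assertions.
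\end{proof}

\begin{lemma}\label{lem:density}
Fix bounded functions $F,G$. For almost every $\beta$ such that $\inf\alpha>0$, the spectral measure of the pair $(F/\alpha,G/\alpha)$ for $\Psi^\alpha$ equals $\frac1{2\pi}\mathcal D^{F,G}(E)\,dE$ on $\R\setminus\{0\}$.
\end{lemma}

\begin{proof}
The spectral measure $\mu$ is defined by
$$
\int_\R e^{\imath E\tau}\,d\mu(E)=\int_\Omega(F/\alpha)(\Psi^\alpha_\tau z)\,\overline{G(z)}\,d\nu(z).
$$
Let $\psi\in C_c^\infty(\R\setminus\{0\})$, and put $\hat\psi(\tau)=\int\psi(E)e^{-\imath E\tau}dE$. We use Fourier inversion and, for each $z$, the substitution $\tau=A_t(z)$, for which $d\tau=\alpha(\Psi_tz)\,dt$. This gives
\begin{align*}
2\pi\int\psi\,d\mu&=\int_\Omega\int_\R\hat\psi(A_t(z))F(\Psi_tz)\overline{G(z)}\,dt\,d\nu(z)\\
&=\lim_{R\to\infty}\int_\R\psi(E)\,\mathcal D^{F,G}_{[-R,R]}(E)\,dE .
\end{align*}
The double integral converges absolutely, since $|A_t|\geq|t|\inf\alpha$. We conclude by Lemma~\ref{lem:tail}, applied to a countable exhaustion of $\R\setminus\{0\}$ by compact sets.
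\end{proof}

\subsection{Multiplicity}\label{ss:mult}

Choose a horizontal segment $I_0\subset M$ and $t_0>0$ such that the flow box $\{\varphi_sx:x\in I_0,\ 0<s<t_0\}$ is embedded. Let $\mathcal B\subset\Omega$ be its preimage. For $z\in\mathcal B$, let $x(z)\in I_0$ be the transverse coordinate.

Since $\varphi$ has no closed orbits, the conditions $z,\Psi_tz\in\mathcal B$ and $x(\Psi_tz)=x(z)$ mean that both points belong to the same passage through the box. Let $\mathcal S$ be the set of such pairs $(t,z)$, and put
$$
\mathcal D_*(E):=\int_{\mathcal S}e^{-\imath EA_t(z)}\,dt\,d\nu(z).
$$
For every $\beta$ this is an entire function of $E$, and $\mathcal D_*(0)>0$. So it is non-zero for almost every $E\in\R$.

\begin{lemma}\label{lem:gram}
Let $k\geq1$ and let $\mathcal C\subset\R\setminus\{0\}$ be compact. There are functions $F^m_1,\dots,F^m_k$, $m\geq1$, bounded by $1$ and independent of $\beta$, such that for all $i,j$
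$$
\mathcal D^{F^m_i,F^m_j}\longrightarrow\delta_{ij}\mathcal D_*\quad\text{in }L^2(\PP\times\mathcal C)\text{ as }m\to\infty .
$$
\end{lemma}

\begin{proof}
Cut $I_0$ into $m$ equal intervals, and let $\mathcal B_1,\dots,\mathcal B_m$ be the corresponding parts of $\mathcal B$. Put $F_i^m=\sum_l\varsigma_{il}1_{\mathcal B_l}$, where the $\varsigma_{il}$ are independent uniform random signs. For fixed $R\geq t_0$,
$$
\mathcal D^{F^m_i,F^m_j}_{[-R,R]}=\sum_{l,l'}\varsigma_{il}\varsigma_{jl'}d_{ll'},\qquad
d_{ll'}:=\mathcal D_{[-R,R]}^{1_{\mathcal B_l},1_{\mathcal B_{l'}}} .
$$
We have $\sum_l|d_{ll'}|\leq2R/m$ for each $l'$. So the variance of this sum with respect to the signs is at most $2\sum_{l,l'}|d_{ll'}|^2\leq8R^2/m$.

Its mean is $\delta_{ij}\sum_ld_{ll}$. The difference $\sum_ld_{ll}-\mathcal D_*$ is bounded by the measure of the set of pairs $(t,z)$ such that $|t|\leq R$, both $z$ and $\Psi_tz$ lie in $\mathcal B$, and
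$$
0<|x(\Psi_tz)-x(z)|\leq|I_0|/m .
$$
This measure tends to zero as $m\to\infty$. Both estimates are uniform in $E$ and $\beta$.

By Lemma~\ref{lem:tail}, the error made by truncating at $R$ is at most $\epsilon(R)$ for every choice of signs. Letting first $m\to\infty$ and then $R\to\infty$, we find that the average over the signs of
$$
\sum_{i,j}\big\|\mathcal D^{F^m_i,F^m_j}-\delta_{ij}\mathcal D_*\big\|^2_{L^2(\PP\times\mathcal C)}
$$
tends to zero. For each $m$, choose signs for which this sum is at most its average.
\end{proof}

\subsection{Proofs of the main results}\label{ss:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:ext}]
Apply Lemma~\ref{lem:density} to a countable family of bounded functions $F$ which is dense in $L^2(\nu)$. When $\inf\alpha>0$, the functions $F/\alpha$ are dense in $L^2(\alpha\nu)$. So for almost every such $\beta$ the spectrum of $\Psi^\alpha$ is absolutely continuous on $\R\setminus\{0\}$. A time-change of an ergodic flow is ergodic, so the eigenvalue $0$ corresponds only to the constants.

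The Koopman group on functions of zero average therefore acts by multiplication by $e^{\imath E\tau}$ on a direct integral $\int^\oplus_\R\mathcal H_E\,dE$ of separable Hilbert spaces. By Lemma~\ref{lem:density}, the matrix
$$
\frac1{2\pi}\big(\mathcal D^{F^m_i,F^m_j}(E)\big)_{i,j\leq k}
$$
is the Gram matrix of $k$ vectors in $\mathcal H_E$. By Lemma~\ref{lem:gram}, along a subsequence these matrices converge to $\frac1{2\pi}\mathcal D_*(E)\,\mathrm{Id}$ for almost every $(\beta,E)$ with $E\in\mathcal C$. The limit is invertible for almost every $E$.

Hence, almost surely, $\dim\mathcal H_E\geq k$ for almost every $E\in\mathcal C$. We let $k\to\infty$ and exhaust $\R\setminus\{0\}$ by countably many compact sets. It follows that $\mathcal H_E$ has countably infinite dimension for almost every $E\in\R$, which is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $\varphi$ is weakly mixing and $c\neq0$, the flow $\Phi$ is ergodic. Apply Theorem~\ref{thm:ext} with $\Omega=Y$. The properties of $\PP$ were established at the end of section~\ref{sec:decoupling}.
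\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Take $c=c_1$. The flow on $M\times\T^k$ is ergodic, because $\varphi$ is weakly mixing and the speeds are rationally independent. It is an extension of $\Phi$. Regard $\PP$ as a measure on $C^\infty(M\times\T^k)$.

Let $\mathcal Z$ be the set of positive smooth $\alpha$ whose time-change fails to have countable Lebesgue spectrum. This set is Borel, since the Koopman group depends measurably on $\alpha$ and unitary equivalence classes are orbits of a Polish group. By Theorem~\ref{thm:ext}, every translate of $\mathcal Z$ is $\PP$-null. As $\PP$ is a Radon probability measure, this means that the complement of $\mathcal Z$ is prevalent.

A centered Gaussian measure gives positive mass to every neighborhood of $0$, so $\mathcal Z$ has empty interior. Finally, mixing follows from absolute continuity by the Riemann--Lebesgue lemma.
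\end{proof}

\end{document}
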